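\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\allowdisplaybreaks

\begin{document}
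\begin{frontmatter}
\title{Nonlinear instability of planar Poiseuille flow with amplitude independent of the Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At high Reynolds number the planar Poiseuille flow is destabilized by Tollmien-Schlichting waves. Their growth rate vanishes with the viscosity, and so does the amplitude that such waves have been proved to reach. In this paper, we show that in three dimensions they reach an amplitude of order one. For the full Navier-Stokes equations of a heat-conducting gas with no-slip walls, at any Mach number, we construct exact smooth solutions which issue from the Poiseuille flow at $t=-\infty$ and depart from all parallel flows by a distance independent of the Reynolds number. The departure takes place on the viscous time scale. The same holds for isentropic and for incompressible fluids. The proof is based on a nonlinear form of Squire's transformation, a construction of Tollmien-Schlichting waves with heat conduction, and an expansion of the growing solution which converges uniformly in a singular low Mach number limit. Neither symmetry nor concavity of the profile is needed.
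\end{abstract}
\end{frontmatter}

\section{Introduction}

A central aim of hydrodynamic stability theory is to explain how small disturbances destroy a laminar flow at high Reynolds number. The planar Poiseuille flow is the classical test case. It has no growing mode for the incompressible Euler equations, but a small viscosity $\eps$ creates growing long waves, as predicted by Heisenberg, Tollmien and Lin, cf. \cite{DR}. These Tollmien-Schlichting waves were constructed by Grenier-Guo-Nguyen for channel flows \cite{GGN2} and for boundary layers \cite{GGN1}. We refer to \cite{BGH,CWZ,LWZ} for the neutral curves and the bifurcations along them.

For a gas, the formal theory is due to Lees-Lin \cite{LL} and Dunn-Lin \cite{DL}. The rigorous constructions known to us concern the two-dimensional isentropic model. Subsonic boundary layers were treated by T.~Yang and Z.~Zhang \cite{YZ} and by Masmoudi-Wang-Wu-Zhang \cite{MWWZ}. Our starting point is the work of A.~Yang and Z.~Zhang \cite{AYZ}. They proved that concave channel flows with Mach number below $1/\sqrt3$ have a mode of frequency $\eps^{1/7}$ and growth rate $\eps^{3/7}$. See \cite{KN,MWWZ2} for other mechanisms, which act at high Mach number.

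A growing mode bears on transition only if it carries the flow far from the laminar state. At a fixed viscosity, linear instability of an incompressible flow implies nonlinear instability \cite{Yu}, but the distance reached may tend to zero with $\eps$. For profiles which are unstable already for the Euler equations, a distance of order one in $L^\infty$ was obtained by Grenier-Nguyen \cite{GN1}, following \cite{G}. For Tollmien-Schlichting waves, the available results reach only a positive power of the viscosity \cite{BG2,GN2}. For shear layers, Bian-Grenier \cite{BG2} obtain the amplitude $\eps^{\frac14+}$, with a small additional force. Whether these waves can reach order one is posed as an open question in \cite{BG1}, where it is conjectured that in two dimensions they saturate at the size $\eps^{1/4}$.

In this paper we show that in three dimensions the amplitude does reach order one. We work with the full equations of a viscous, heat-conducting ideal gas in the channel $\{(x,y,z)\in\mathbb{R}^3\mid -1<y<1\}$:
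\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho\vec U)=0,\qquad P=\rho T,\\
&\rho D_t\vec U+\frac{1}{\gamma m^2}\nabla P=\eps\nabla\cdot\mathbb{S}+\eps\rho F(y)\vec e_1,\\
&\rho D_tT-\frac{\gamma-1}{\gamma}D_tP=\eps\nabla\cdot(\kappa(T)\nabla T)+\eps(\gamma-1)m^2\,\mathbb{S}:\nabla\vec U,\\
&\vec U|_{y=\pm1}=\vec 0,\qquad T|_{y=\pm1}=T_\pm .
\end{aligned}\right.
\end{equation}
Here $\rho,\vec U,T,P$ are the density, velocity, temperature and pressure, $D_t=\pa_t+\vec U\cdot\nabla$, and
\[
\mathbb{S}=\mu(T)(\nabla\vec U+\nabla\vec U^{\top})+\lambda(T)(\nabla\cdot\vec U)\mathbb{I}.
\]
The Mach number $m>0$, the adiabatic exponent $\gamma>1$ and the wall temperatures $T_\pm>0$ are arbitrary. The coefficients $\mu,\lambda,\kappa$ are real analytic on $(0,\infty)$, with $\mu>0$, $\kappa>0$ and $\mu+\lambda\ge0$. The force $F$ is real analytic on $[-1,1]$.

A Poiseuille-type flow is a steady solution $(\rho_s,U_s(y)\vec e_1,T_s(y))$ with $\rho_s=1/T_s$. Thus
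\begin{equation}\label{steady}
(\mu(T_s)U_s')'=-F/T_s,\qquad (\kappa(T_s)T_s')'=-(\gamma-1)m^2\mu(T_s)|U_s'|^2,
\end{equation}
with $U_s(\pm1)=0$ and $T_s(\pm1)=T_\pm$. We assume only that
\begin{equation}\label{as}
U_s>0\ \text{ in }(-1,1),\qquad U_s'(-1)>0>U_s'(1).
\end{equation}
Such a flow is analytic on $[-1,1]$ and does not depend on $\eps$. It exists whenever $F>0$ and $\mu,\kappa$ are constants, positive powers of $T$, or given by Sutherland's law; see Lemma \ref{lemA1}. The plane Poiseuille flow corresponds to constant $F$.

We study solutions which depend on $x$ and $z$ through one oblique variable
\[
\xi=\beta x+\sqrt{1-\beta^2}\,z,\qquad 0<\beta\le1 .
\]
The main result is the following.

\begin{theorem}\label{thm1}
Let $m>0$, and let a Poiseuille-type flow satisfy \eqref{as}. There are positive constants $\eps_0,\nu,k,\sigma_0,\delta_0$ and $C_q$, $q\in\mathbb{N}$, all independent of $\eps$, with the following property. For every $0<\eps\le\eps_0$, the system \eqref{NS} has a smooth solution on $-\infty<t\le0$ such that
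\begin{equation}\label{main1}
\big\|(\rho-\rho_s,\ \vec U-U_s\vec e_1,\ T-T_s)(t)\big\|_{C^q}\le C_q\,e^{\sigma_0\eps t}\qquad\text{for all }t\le0,\ q\in\mathbb{N},
\end{equation}
and
\begin{equation}\label{main2}
\inf_{\vec V=\vec V(y)}\big\|\vec U(0)-\vec V\big\|_{L^2}\ge\delta_0 .
\end{equation}
The solution is a function of $(t,\xi,y)$ with $\beta=\eps/\nu$, and has period $2\pi/k$ in $\xi$. The $L^2$ norm is taken over one period cell in $(\xi,y)$.
\end{theorem}

The solution grows out of a Tollmien-Schlichting wave of the heat-conducting system. We construct these waves first.

\begin{theorem}\label{thm2}
Under the same assumptions, there are $K>0$ and $\hat c_0\in\mathbb{C}$ with $\im\hat c_0>0$ such that, if $0<\beta\le1$ and $\nu=\eps/\beta$ is sufficiently small, the linearization of \eqref{NS} has a non-zero solution $e^{ik(\xi-c\beta t)}(\hat\rho,\hat U,\hat T)(y)$ with
\[
k=(Kh)^{1/2},\qquad c=h\big(\hat c_0+o(1)\big),\qquad h=(\nu^2/K)^{1/7}.
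\]
Here $o(1)\to0$ as $\nu\to0$, uniformly in $\beta$.
\end{theorem}

\begin{corollary}\label{cor}
Let $U_s$ be analytic on $[-1,1]$, vanish at $y=\pm1$ and satisfy \eqref{as}, for instance $U_s=1-y^2$. Let $\mu=1$ and $F=-U_s''$. Then both theorems hold for the three-dimensional isentropic equations with constant viscosities and any analytic pressure law with $P'(1)>0$, around $(1,U_s\vec e_1)$. They also hold for the three-dimensional incompressible equations.
\end{corollary}

Some comments on these statements follow.

\begin{remark}
Start the solution of Theorem \ref{thm1} at a large negative time. For any $q$ and any small $\delta>0$, this gives a perturbation of size $\delta$ in $C^q$ which reaches the size $\delta_0$ in $L^2$, and hence order one in $L^\infty$, within a time $C\eps^{-1}|\log\delta|$. No force is added, and $\delta$ is not tied to $\eps$. This distinguishes the result from the lift-up effect \cite{La}, whose amplification factor is finite at each Reynolds number.
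\end{remark}

\begin{remark}
The mode in Theorem \ref{thm2} grows at a rate $\approx\beta^{4/7}\eps^{3/7}$. For $\beta=1$ these are the scales of \cite{AYZ}. Theorem \ref{thm1} uses the other end $\beta\approx\eps$, where the rate is of order $\eps$. We do not decide whether order one can be reached in two dimensions, or on the shorter time scale $\eps^{-3/7}$. In particular, there is no conflict with the conjecture in \cite{BG1}.
\end{remark}

\begin{remark}
The solution is constant along the wave crests, which make an angle $O(\eps)$ with the stream. Hence it fits in a rectangular periodic box of fixed size, one side of which is turned by $O(\eps)$ from the direction of the force.
\end{remark}

\begin{remark}
To our knowledge Theorem \ref{thm1} is new even for incompressible fluids. In that case it has a short proof, which also works in a half space. We give it in Proposition \ref{propA}. It answers the three-dimensional version of the question in \cite{BG1}.
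\end{remark}

We now describe the proof. By the transformation of Squire \cite{Sq}, used for gases in \cite{DL}, an oblique wave sees a two-dimensional flow with viscosity $\nu=\eps/\beta$ and Mach number $\beta m$. We apply this transformation to the nonlinear equations, and we keep $\nu$ fixed as $\eps\to0$. The velocity in the $(\xi,y)$-plane is then multiplied by the small factor $\beta$. The velocity along the crests is not, and it is this component which becomes of order one. The linear consequences of the transformation for transient growth are studied in \cite{JC}. Tilt angles of order $\eps$, and streaks of order one driven by weak waves, appear in the formal theories \cite{DH} and \cite{HS} respectively.

For an incompressible fluid the reduced system does not contain $\beta$. For a gas it does, and $\beta\to0$ is a singular low Mach number limit with no-slip walls and temperature variations of order one; see \cite{GJJO} for a recent study of this limit. Moreover, the velocity along the crests acts back on the other unknowns through viscous heating. So we need a growing mode of the limit system, and a nonlinear solution on an infinite time interval whose size is uniform in $\beta$.

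The growing mode is constructed by following the displacement of the streamlines, which is almost constant outside two wall layers. We never eliminate the pressure, so the sonic singularity of the compressible Orr-Sommerfeld equation does not arise. A compactness argument gives the dispersion relation, and we solve it by Rouch\'e's theorem as in \cite{AYZ}.

The nonlinear solution is a series in powers of the growing mode, an idea taken from \cite{G,GN1}. The $n$-th term has growth rate $\approx n$ and frequencies $O(n)$. In this sector sound waves cannot resonate, and we prove a resolvent estimate with no loss of derivatives, uniformly in the Mach number. The normal transport of the density would still lose a derivative. We remove it by a semi-Lagrangian coordinate, as in \cite{Za}. Finitely many low harmonics may be resonant, and we handle them by a Laurent expansion of the resolvent. No spectral assumption is needed.

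The paper is arranged as follows. Section 2 contains the reduction. The growing modes are constructed in Section 3, and the resolvent estimate is proved in Section 4. In Section 5 we sum the series and prove Theorem \ref{thm1}. Auxiliary lemmas and the half-space result are in the Appendices.

{\it Regime of parameters:} In Section 3, $\nu\to0$ and $\beta\in[0,1]$ is arbitrary. In Sections 4 and 5, $\nu$ is small but fixed, and $\beta=\eps/\nu\to0$.

{\it Notations:} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants never depend on $\eps$ or $\beta$. In Sections 4 and 5 they may depend on $\nu$. The norm and the Hermitian product of $L^2(-1,1)$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and $\|\cdot\|_\infty$ is the supremum norm.

\section{Oblique solutions}

\subsection{Squire's transformation}
Let $\beta_\perp=\sqrt{1-\beta^2}$, $\vec e_\xi=\beta\vec e_1+\beta_\perp\vec e_3$ and $\vec e_\perp=\beta_\perp\vec e_1-\beta\vec e_3$, so that $\vec e_1=\beta\vec e_\xi+\beta_\perp\vec e_\perp$. Set
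\begin{gather*}
\tau=\beta t,\qquad \nu=\eps/\beta,\qquad M=\gamma^{1/2}m\beta,\\
b=\frac{\gamma-1}{\gamma},\qquad m_1=(\gamma-1)m^2\beta_\perp^2,\qquad \chi=T_s'/T_s .
\end{gather*}
We look for solutions of the form
\begin{equation}\label{ansatz}
\begin{gathered}
\vec U=U_s\vec e_1+\beta(u\vec e_\xi+v\vec e_2)+\beta_\perp w\,\vec e_\perp,\\
T=T_se^{\theta},\qquad \rho=\rho_se^{\varpi-\theta},\qquad \varpi=M^2p+\langle p\rangle .
\end{gathered}
\end{equation}
The unknown $\Xi=(p,u,v,w,\theta)$ depends on $(\tau,\xi,y)$ and is periodic in $\xi$, and $\langle p\rangle$ is the average of $p$ over a period cell. Thus $P=e^\varpi$ and $\nabla\varpi=M^2\nabla p$. The term $\langle p\rangle$ lets the mean pressure change by order one as the gas is heated.

From now on $\nabla=(\pa_\xi,\pa_y)$. Put $\bv=(u,v)$, $\mathbf{e}=(1,0)$, $\bV=U_s\mathbf{e}+\bv$, and
\[
D=\pa_\tau+\bV\cdot\nabla,\qquad S=\mu(T)(\nabla\bV+\nabla\bV^\top)+\lambda(T)(\dv\bV)\mathbb{I}.
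\]
Then $D_t=\beta D$, $(\gamma m^2)^{-1}\nabla P=\beta^2e^\varpi\nabla p$, and
\[
\mathbb{S}:\nabla\vec U=\beta^2S:\nabla\bV+\beta_\perp^2\mu|\nabla(U_s+w)|^2 .
\]
Hence \eqref{ansatz} solves \eqref{NS} provided that $\bv,w,\theta$ vanish at $y=\pm1$ and
\begin{equation}\label{red}
\left\{\begin{aligned}
&D(\varpi-\theta)-\chi v+\dv\bv=0,\\
&\rho(D\bv+U_s'v\,\mathbf{e})+e^\varpi\nabla p=\nu\dv S+\nu\rho F\mathbf{e},\\
&\rho(Dw+U_s'v)=\nu\dv\big(\mu\nabla(U_s+w)\big)+\nu\rho F,\\
&e^\varpi\big(D(\theta-b\varpi)+\chi v\big)=\nu\dv(\kappa\nabla T)\\
&\hspace{35mm}+\nu bM^2S:\nabla\bV+\nu m_1\mu|\nabla(U_s+w)|^2 .
\end{aligned}\right.
\end{equation}
We regard $\nu$ and $\beta$ as independent parameters in \eqref{red}. The system then makes sense for $\beta=0$ as well.

\subsection{The linearized operator}
Write $\mu_s=\mu(T_s)$, $\lambda_s=\lambda(T_s)$, $\mu_1=T_s\mu'(T_s)$ and $\kappa_1=T_s\kappa(T_s)$. For a mode $e^{\omega\tau+i\alpha\xi}\Xi(y)$ we set
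\[
\nabla=(i\alpha,\pa_y),\qquad \Lambda=\omega+i\alpha U_s,
\]
and we note that $\langle p\rangle=0$ unless $\alpha=0$. The linearization of \eqref{red}, with a source $f=(f_0,\mathbf{f},f_3,f_4)$, reads
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\Lambda(\varpi-\theta)-\chi v+\dv\bv=f_0,\\
&\rho_s(\Lambda\bv+U_s'v\,\mathbf{e})+\nabla p-\nu\dv\dot S-\nu\rho_sF(\varpi-\theta)\mathbf{e}=\mathbf{f},\\
&\rho_s(\Lambda w+U_s'v)-\nu\dv(\mu_s\nabla w)-\nu(\mu_1U_s'\theta)'-\nu\rho_sF(\varpi-\theta)=f_3,\\
&\Lambda(\theta-b\varpi)+\chi v-\nu\Delta(\kappa_1\theta)-\nu\dot Q=f_4,
\end{aligned}\right.
\end{equation}
where
\begin{align*}
\dot S&=\mu_s(\nabla\bv+\nabla\bv^\top)+\lambda_s(\dv\bv)\mathbb{I}+\mu_1U_s'\theta\begin{pmatrix}0&1\\1&0\end{pmatrix},\\
\dot Q&=(\gamma-1)m^2\mu_1|U_s'|^2\theta+2\mu_sU_s'\big(bM^2(u'+i\alpha v)+m_1w'\big).
\end{align*}
We denote the left hand side of \eqref{lin} by $\CL_\beta(\omega,\alpha)\Xi$. The operator
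\begin{equation}\label{op}
\CL_\beta(\omega,\alpha):H^1\times(H^2\cap H^1_0)^4\longrightarrow H^1\times(L^2)^4
\end{equation}
is affine in $\omega$, and it is continuous in $\beta\in[0,1]$ for the operator norm.

\begin{lemma}\label{lemF}
If $\re\omega>0$ and $\alpha\in\mathbb{R}$, then \eqref{op} is a Fredholm operator of index zero.
\end{lemma}
\begin{proof}
Dropping $\langle p\rangle$ from $\varpi$ changes the operator by rank at most one. The first equation then gives $v'$. Insert its derivative in the normal momentum equation. The coefficient of $p'$ becomes $1+\nu(2\mu_s+\lambda_s)M^2\Lambda$, whose real part is at least $1$. The other three equations give $u'',w'',\theta''$. So \eqref{lin} is a regular first order system for $(p,v,u,u',w,w',\theta,\theta')$ with a source in $L^2$. Without boundary conditions the operator is onto, and its kernel has dimension $8$. Imposing the $8$ boundary conditions lowers the index to zero.
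\end{proof}

\section{Growing modes}

Let $K>0$ be fixed, let $h\to0$, and put
\begin{equation}\label{scal}
k^2=Kh,\qquad \nu=kh^3,\qquad c=h\hat c .
\end{equation}
The aim of this section is the following result, which includes the value $\beta=0$.

\begin{proposition}\label{prop3}
There are $K>0$ and $\hat c_0$ with $\im\hat c_0>0$ such that, for small $h$ and every $\beta\in[0,1]$, the operator $\CL_\beta(-ikc,k)$ has a non-trivial kernel for some $\hat c=\hat c_0+o(1)$, uniformly in $\beta$. Every non-zero element of this kernel has $v\not\equiv0$ and $w\not\equiv0$.
\end{proposition}

Let $\hat c$ range over a closed disk $\CB\subset\{\im\hat c>0\}$. All estimates below are uniform in $\hat c\in\CB$ and $\beta\in[0,1]$. We study the response to a constant normal force:
\begin{equation}\label{forced}
\CL_\beta(-ikc,k)\Xi=\big(0,(0,h\mathfrak{f}),0,0\big),\qquad \mathfrak{f}\in\mathbb{C}.
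\end{equation}
Solutions of \eqref{forced} are smooth, by the proof of Lemma \ref{lemF}.

\subsection{Inviscid region}
Define
\begin{equation}\label{wt}
\begin{gathered}
d(y)=h+1-|y|,\qquad L(y)=\big(h^3/d(y)\big)^{1/2},\\
\|f\|_*=\sup_y\big(|f|+L|f'|+L^2|f''|\big).
\end{gathered}
\end{equation}
Then $h^{3/2}\lesssim L\le h$ and $h^3/L=dL\le dh$. By \eqref{as} and $\im c\approx h$, we have $|U_s-c|\approx d$. Write $v=-ik\phi$, and introduce the displacement $A=\phi/(U_s-c)$. We measure a solution of \eqref{forced} by
\[
Z=\|u\|_*+\|w\|_*+\|\theta\|_*+\|A\|_\infty+h^{-1}\|p\|_\infty+|\mathfrak{f}| .
\]

\begin{lemma}\label{lem31}
For small $h$, every solution of \eqref{forced} satisfies
\begin{align}
&Z\lesssim\|A\|_\infty+h^{-1}\|p\|_\infty+|\mathfrak{f}|,\label{Z}\\
&|A(y)-A(0)|\lesssim\big(h/d(y)+h|\log h|\big)Z,\label{A}\\
&p(y)-p(-1)=h\int_{-1}^y\big(\mathfrak{f}-K\rho_s(U_s-c)^2A\big)\dd y'+O(h^2Z).\label{p}
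\end{align}
\end{lemma}
\begin{proof}
The first equation of \eqref{lin} is
\begin{equation}\label{e0}
\phi'=u+\chi\phi+(U_s-c)(M^2p-\theta)=u+O(dZ).
\end{equation}
Divide the equations for $u,w,\theta$ by $k$. Apart from the second derivatives, the terms carrying the factor $\nu/k=h^3$ are $O(h^3Z/L)=O(hdZ)$. So is $(U_s-c)p$. Hence
\begin{align}
i\big((U_s-c)u-U_s'\phi\big)+iT_sp-h^3T_s\mu_su''&=O(hdZ),\label{e1}\\
i\big((U_s-c)w-U_s'\phi\big)-h^3T_s\mu_sw''&=O(hdZ),\label{e2}\\
i\big((U_s-c)\theta-\chi\phi\big)-h^3\kappa_1\theta''&=O(hdZ).\label{e3}
\end{align}
Lemma \ref{lemA2} bounds $\|u\|_*+\|w\|_*+\|\theta\|_*$ by $C(\|A\|_\infty+h^{-1}\|p\|_\infty+hZ)$. This gives \eqref{Z}.

By \eqref{e0} and \eqref{e3}, $\phi'=u+ih^3\kappa_1\theta''+O(hdZ)$. Together with \eqref{e1}, this yields
\[
A'=\frac{(U_s-c)\phi'-U_s'\phi}{(U_s-c)^2}
=-\frac{T_s(p+ih^3\mu_su'')}{(U_s-c)^2}+\frac{ih^3\kappa_1\theta''}{U_s-c}+O(hZ/d).
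\]
Integrate from $0$ to $y$. The pressure contributes $O(hZ/d(y))$, and the last term contributes $O(h|\log h|Z)$. In the terms with $u''$ and $\theta''$ we integrate by parts once and use $h^3(|u'|+|\theta'|)\le h^{3/2}d^{1/2}Z$. They contribute $O((h/d(y))^{3/2}Z)$. This proves \eqref{A}.

Finally, the normal momentum equation is
\[
(p-\nu\dot S_{22})'=h\mathfrak{f}-k^2\rho_s(U_s-c)\phi+i\nu k\dot S_{12}.
\]
Here $\nu k=Kh^4$, $\dot S_{22}=O(kZ)$ by \eqref{e0}, and $\dot S_{12}=O(h^{-3/2}Z)$. Integration gives \eqref{p}.
\end{proof}

\subsection{Boundary layers}
Let $a_\pm=|U_s'(\pm1)|$, $\rho_\pm=1/T_\pm$, $\mu_\pm=\mu(T_\pm)$, and
\[
\ell_\pm=e^{\pi i/6}\Big(\frac{\rho_\pm a_\pm}{\mu_\pm}\Big)^{1/3},\qquad z_\pm=-\frac{\ell_\pm\hat c}{a_\pm},\qquad I_0=\int_{-1}^1\rho_sU_s^2\,\dd y .
\]
With the Airy function $\Ai$, define
\begin{equation}\label{disp}
\begin{gathered}
\mathcal{I}(z)=\int_z^{+\infty}\Ai(z')\,\dd z',\qquad G(z)=-\frac{\Ai'(z)}{z\,\mathcal{I}(z)},\\
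\CD(\hat c)=KI_0-\hat c\sum_\pm\rho_\pm a_\pm G(z_\pm).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem32}
Suppose that $\mathcal{I}(z_\pm)\ne0$ for $\hat c\in\CB$. As $h\to0$, every solution of \eqref{forced} satisfies
\begin{equation}\label{key3}
Z\lesssim|A(0)|,\qquad |\CD(\hat c)A(0)-2\mathfrak{f}|\le o(1)|A(0)| .
\end{equation}
\end{lemma}
\begin{proof}
Take any sequence of solutions with $h\to0$ and $Z=1$. After extraction, $\hat c$ and $\mathfrak{f}$ converge to limits, denoted by the same letters, while $A(0)\to A_0$ and $h^{-1}p(\pm1)\to P_\pm$. It suffices to show that $\CD(\hat c)A_0=2\mathfrak{f}$ and $A_0\neq0$.

Let $Y=(1+y)/h$. In the lower half of the channel, $|\pa_Y^ju|\le(1+Y)^{j/2}$ for $j\le2$. After a further extraction, $u$ and $\phi/h$ converge locally uniformly in $Y\ge0$ to functions $\underline{u}$ and $\Phi$. By \eqref{p}, $p/h\to P_-$ in the same sense. From \eqref{e0} and \eqref{e1},
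\begin{equation}\label{bl}
\begin{gathered}
\Phi'=\underline{u},\qquad \Phi(0)=\underline{u}(0)=0,\\
i\rho_-\big((a_-Y-\hat c)\underline{u}-a_-\Phi\big)+iP_-=\mu_-\underline{u}'' .
\end{gathered}
\end{equation}
Differentiating, we find $\mu_-\underline{u}'''=i\rho_-(a_-Y-\hat c)\underline{u}'$. As $\underline{u}'$ grows at most polynomially, $\underline{u}'=B\Ai(\ell_-Y+z_-)$ for a constant $B$. The limit of \eqref{A} is
\[
\Big|\frac{\Phi(Y)}{a_-Y-\hat c}-A_0\Big|\lesssim\frac1{1+Y}.
\]
Therefore $a_-A_0=\underline{u}(\infty)=B\ell_-^{-1}\mathcal{I}(z_-)$. At $Y=0$, \eqref{bl} gives $iP_-=\mu_-B\ell_-\Ai'(z_-)$. Eliminating $B$ and using $\mu_-\ell_-^3=i\rho_-a_-$, we obtain
\[
P_-=\rho_-a_-\hat c\,G(z_-)A_0 .
\]
At the upper wall the same argument applies to $-u$, $\phi/h$ and $-p/h$, with $Y=(1-y)/h$. It gives $P_+=-\rho_+a_+\hat c\,G(z_+)A_0$. On the other hand, \eqref{A} and \eqref{p} imply $P_+-P_-=2\mathfrak{f}-KI_0A_0$. Hence $\CD(\hat c)A_0=2\mathfrak{f}$.

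Suppose that $A_0=0$. Then $\mathfrak{f}=P_\pm=0$, and $B=0$ at both walls. Thus $A\to0$ uniformly on $\{d\le Rh\}$ for every $R$, while \eqref{A} gives $|A|\lesssim R^{-1}+o(1)$ elsewhere. So $\|A\|_\infty\to0$, and $h^{-1}\|p\|_\infty\to0$ by \eqref{p}. This contradicts \eqref{Z}.
\end{proof}

\subsection{Dispersion relation}

\begin{lemma}\label{lem33}
For $K$ large, there is a closed disk $\CB\subset\{\im\hat c>0\}$ on which $\mathcal{I}(z_\pm)\neq0$, and in whose interior $\CD$ has exactly one zero $\hat c_0$.
\end{lemma}
\begin{proof}
For $|\arg z|\le\frac{11}{12}\pi$ and $|z|\to\infty$ one has (see the appendix of \cite{DR})
\begin{align*}
\Ai'(z)&=-\frac{z^{1/4}}{2\sqrt\pi}e^{-\frac23z^{3/2}}\Big(1+\frac7{48}z^{-3/2}+O(|z|^{-3})\Big),\\
\mathcal{I}(z)&=\frac{z^{-3/4}}{2\sqrt\pi}e^{-\frac23z^{3/2}}\Big(1-\frac{41}{48}z^{-3/2}+O(|z|^{-3})\Big).
\end{align*}
Thus $\mathcal{I}(z)\ne0$ and $G(z)=1+z^{-3/2}+O(|z|^{-3})$. If $\hat c$ is large and $\arg\hat c$ is small, then $\arg z_\pm$ is close to $-\frac56\pi$, and $z_\pm^{-3/2}=-e^{\pi i/4}a_\pm(\mu_\pm/\rho_\pm)^{1/2}\hat c^{-3/2}$. Hence
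\[
\CD(\hat c)=KI_0-I_1\hat c+e^{\pi i/4}I_2\,\hat c^{-1/2}+O(|\hat c|^{-2}),
\]
where $I_1=\sum_\pm\rho_\pm a_\pm$, $I_2=\sum_\pm a_\pm^2(\rho_\pm\mu_\pm)^{1/2}$, and the error does not depend on $K$. Set
\[
c_*=\frac{KI_0}{I_1},\qquad \hat c_1=c_*+e^{\pi i/4}\frac{I_2}{I_1}c_*^{-1/2},\qquad \CB=\{|\hat c-\hat c_1|\le c_*^{-1}\}.
\]
For $K$ large, $\CB$ lies in the upper half plane, and $\CD(\hat c)=-I_1(\hat c-\hat c_1)+O(c_*^{-2})$ on $\CB$. The lemma follows from Rouch\'e's theorem.
\end{proof}

{\bf Proof of Proposition \ref{prop3} and Theorem \ref{thm2}:} Fix $K$, $\CB$ and $\hat c_0$ as in Lemma \ref{lem33}. Let $\CB'$ be any closed disk centered at $\hat c_0$ in the interior of $\CB$. Suppose that, along a sequence $h\to0$ with arbitrary values of $\beta$, the operator $\CL_\beta(-ikc,k)$ is injective for all $\hat c\in\CB'$. By Lemma \ref{lemF} it is invertible. Solve \eqref{forced} with $\mathfrak{f}=1$. Then $A(0)$ is a holomorphic function of $\hat c$ near $\CB'$. Since $\CD\ne0$ on $\pa\CB'$, \eqref{key3} shows that $A(0)$ is bounded there, and that $\CD A(0)-2\to0$ uniformly on $\pa\CB'$. At $\hat c_0$ this function equals $-2$, contrary to the maximum principle. Hence there is an eigenvalue in $\CB'$ for all small $h$.

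For a non-zero element of the kernel, \eqref{key3} gives $A(0)\neq0$, so $v\not\equiv0$. Fix $y_0\in(-1,1)$ with $U_s'(y_0)\ne0$. If $w\equiv0$, then \eqref{e2} gives $A(y_0)=O(hZ)$. By \eqref{A}, $A(0)=o(Z)$, which contradicts \eqref{key3}. This proves the proposition. Theorem \ref{thm2} follows by linearizing \eqref{ansatz}. \qed

\section{Control of higher harmonics}

From now on we fix one small $h$ in Proposition \ref{prop3}. This fixes $\nu$ and $k$. Let $c$ be the eigenvalue obtained for $\beta=0$, and put $\sigma=k\im c>0$. Products of $n$ copies of the growing mode and its conjugate have the exponents
\begin{equation}\label{harm}
\omega_{nj}=n\sigma-ijk\re c,\qquad \alpha=jk,\qquad n\ge1,\quad |j|\le n .
\end{equation}
We take $\beta$ so small that $M\le1$. With the convention $1/0=\infty$, set
\[
N=n^{1/2},\qquad W=N+\min(N^2,M^{-1}).
\]
For the exponents \eqref{harm} we have
\begin{equation}\label{sector}
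\begin{gathered}
\re\Lambda=\sigma N^2,\qquad |\alpha|+\|\Lambda\|_{C^2}\lesssim N^2,\\
N\le W\le2N^2,\qquad M^2W\le2MN .
\end{gathered}
\end{equation}
Recall that $\nabla=(i\alpha,\pa_y)$. Define $[f]=N^2\|f\|+N\|\nabla f\|+\|\nabla^2f\|$ and
\begin{align*}
\|\Xi\|_{\CX}&=[\bv]+\|\nabla p\|+N^2\|\nabla\varpi\|+W\big([w]+[\theta]+N^2\|\varpi\|\big),\\
\|f\|_{\CY}&=N\|f_0\|+\|\nabla f_0\|+\inf\big(N^2\|R\|+W\|g_0\|\big)+\|\mathbf{f}\|+W\|(f_3,f_4)\| .
\end{align*}
The infimum is over all decompositions $f_0=\dv R+g_0$ with $R\in(H^1_0)^2$. The weight $W$ is needed because thermal expansion near the walls drives a velocity in the whole channel. For bounded $n$, these norms are equivalent to those in \eqref{op}, uniformly in $\beta$.

\begin{proposition}\label{prop4}
There are $n_0$, $\beta_0>0$ and $C$ such that, for $n\ge n_0$, $|j|\le n$ and $0\le\beta\le\beta_0$, the operator $\CL_\beta(\omega_{nj},jk)$ is invertible and
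\[
\|\Xi\|_{\CX}\le C\|\CL_\beta(\omega_{nj},jk)\Xi\|_{\CY}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lemF}, only the estimate needs proof. If it fails, there is a sequence of solutions of \eqref{lin} with
\[
N\to\infty,\qquad M\to0,\qquad \|\Xi\|_{\CX}=1,\qquad \|f\|_{\CY}\to0 .
\]
We will show that every term of $\|\Xi\|_{\CX}$ tends to zero. Move the lower order terms to the right hand side:
\begin{align}
&\Lambda(\varpi-\theta)+\dv(\bv-R)=\chi v+g_0,\label{C}\\
&\rho_s\Lambda\bv+\nabla p-\nu\dv(\mu_s\nabla\bv)-\nu\nabla\big((\mu_s+\lambda_s)\dv\bv\big)=\mathbf{g},\label{Mo}\\
&\rho_s\Lambda w-\nu\dv(\mu_s\nabla w)=-\rho_sU_s'v+g_3,\label{Wo}\\
&\Lambda(\theta-b\varpi)-\nu\dv(\kappa_1\nabla\theta)=-\chi v+g_4 .\label{H}
\end{align}
The normalization gives $\|(\bv,\nabla\bv)\|+W\|(\varpi,\theta,\nabla\theta,\nabla w)\|\lesssim N^{-1}$, and \eqref{sector} gives $WM^2\|\nabla\bv\|\le2M$. Hence
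\begin{equation}\label{small}
N^2\|R\|+N\|\dv R\|+\|\nabla f_0\|+\|\mathbf{g}\|+W\|(g_0,g_3,g_4)\|\to0 .
\end{equation}

{\it Step 1. Energy estimate.} Put $\mathcal{E}=N^2\|\bv\|+N\|\nabla\bv\|$ and
\[
\CJ=\re\big(\dv(\bv-R),p\big)=-\re(\bv-R,\nabla p).
\]
Note that $M^2\CJ=\re(\dv(\bv-R),\varpi)$. Testing \eqref{Mo} with $\bv$ and using \eqref{small}, we get
\begin{equation}\label{en1}
C^{-1}\mathcal{E}^2\le N^2\CJ+o(1).
\end{equation}
Next test \eqref{C} with $\varpi$ and \eqref{H} with $\theta/b$, and add. The factor of $\Lambda$ is the real form $|\varpi|^2+b^{-1}|\theta|^2-2\re(\varpi\bar\theta)$, which is positive definite since $b<1$. By Young's inequality,
\begin{equation}\label{en2}
C^{-1}N^2\big(\|\varpi\|^2+\|\theta\|^2\big)+M^2\CJ\le CN^{-2}\big(\|v\|+o(1)W^{-1}\big)^2 .
\end{equation}
We claim that $N^2\CJ\le o(1)$. There are two cases.

If $MN^{7/4}\ge1$, then $W\ge M^{-1}$. As $\|v\|\le N^{-2}$, \eqref{en2} gives
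\[
N^2\CJ\le C\big((MN^2)^{-1}+o(1)\big)^2\to0 .
\]

If $MN^{7/4}\le1$, then $W\ge N^{7/4}$. The sum of \eqref{C} and \eqref{H} is
\begin{equation}\label{tot}
\dv(\bv-R)=-(1-b)\Lambda\varpi+\nu\dv(\kappa_1\nabla\theta)+g_0+g_4 .
\end{equation}
In $\CJ$ we may replace $p$ by $p^\circ=p-\langle p\rangle$, and $\|p^\circ\|_\infty\lesssim\|\nabla p\|\le1$. We have $\re(\Lambda\varpi,p^\circ)=\sigma N^2M^2\|p^\circ\|^2$; for $j=0$ this uses that $\Lambda$ is constant. Integration by parts, with the boundary terms, gives
\[
\big|\big(\dv(\kappa_1\nabla\theta),p^\circ\big)\big|\lesssim\|\nabla\theta\|+\|\theta'\|_\infty\lesssim N^{-1/2}W^{-1}\le N^{-9/4},
\]
because $\|\theta'\|_\infty^2\lesssim\|\theta'\|\|\theta'\|_{H^1}$. Finally, $N^2/W\le1+MN^2$. Therefore \eqref{tot} yields
\[
N^2\CJ\le-(1-b)\sigma\big(MN^2\|p^\circ\|\big)^2+CN^{-1/4}+o(1)\big(1+MN^2\|p^\circ\|\big)\le o(1).
\]
The claim is proved, and \eqref{en1} gives $\mathcal{E}\to0$. In particular $W\|v\|\to0$.

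{\it Step 2. Estimates on $\varpi$, $\theta$ and $w$.} By \eqref{en2},
\[
\big(WN^2\|\varpi\|\big)^2\lesssim W^2N^2M^2|\CJ|+o(1).
\]
If $MN\le1$, then $WM\le2$, and the first term on the right is at most $4N^2\|\bv-R\|\|\nabla p\|$. If $MN\ge1$, then $W\le2N$, and this term is at most
\[
W^2N^2\|\varpi\|\|\dv(\bv-R)\|\le2N\|\dv(\bv-R)\| .
\]
Both bounds tend to zero, so $WN^2\|\varpi\|\to0$.

Let $a_0,a_1$ be fixed positive smooth functions. For $\psi\in H^2\cap H^1_0$ one has
\[
[\psi]\lesssim\|a_0\Lambda\psi-\dv(a_1\nabla\psi)\| .
\]
Indeed, testing with $\psi$ bounds $N^2\|\psi\|+N\|\nabla\psi\|$, and then the equation bounds $\|\Delta\psi\|=\|\nabla^2\psi\|$. We apply this to \eqref{Wo} and \eqref{H}, with $b\Lambda\varpi$ as a source, and obtain $W([w]+[\theta])\to0$.

{\it Step 3. Estimates on $\nabla p$, $\nabla\varpi$ and $\nabla^2\bv$.} Write the continuity equation as
\begin{equation}\label{C2}
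\Lambda\varpi+\dv\bv=H,\qquad H=\Lambda\theta+\chi v+f_0 .
\end{equation}
By Step 2, $\|\nabla H\|\lesssim N[\theta]+o(1)\to0$. Test \eqref{Mo} with $\alpha^2\bv$. Since $\alpha^2\re(p,\Lambda\varpi)\ge0$, we get
\[
\|\alpha\nabla\bv\|^2\lesssim\|\alpha p\|\|\alpha H\|+\|\mathbf{g}\|\|\alpha^2\bv\|\to0 .
\]
Then \eqref{C2} gives $N^2\|\alpha\varpi\|\to0$.

For the normal derivative of the pressure we use the device of Matsumura-Nishida \cite{MN}. The second component of \eqref{Mo} and the derivative of \eqref{C2} now show that
\[
p'-\nu(2\mu_s+\lambda_s)v''\to0,\qquad v''+M^2\Lambda p'\to0\qquad\text{in }L^2 .
\]
Thus $(1+\nu(2\mu_s+\lambda_s)M^2\Lambda)p'\to0$. The real part of this factor is at least $C^{-1}(1+M^2N^2)$. Hence $\|p'\|+N^2\|\varpi'\|+\|v''\|\to0$.

The first component of \eqref{Mo} gives $i\alpha p-\nu\mu_su''\to0$ in $L^2$. Pair this with $i\alpha p$ and integrate by parts:
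\[
\|\alpha p\|^2\lesssim o(1)+\|\alpha u'\|\|p\|_{H^1}+|\alpha|\|u'\|_\infty\|p\|_\infty .
\]
Here $\|p\|_{H^1}\lesssim1$, $|\alpha|\|p\|_\infty^2\lesssim\|\alpha p\|\|p\|_{H^1}\lesssim1$, and $|\alpha|\|u'\|_\infty^2\lesssim\|\alpha u'\|\|u'\|_{H^1}\to0$. So $\|\alpha p\|\to0$, and then $\|u''\|\to0$. We have shown that $\|\Xi\|_{\CX}\to0$, which is a contradiction.
\end{proof}

By Proposition \ref{prop4}, for each $j$ the operator $\CL_0(\omega,jk)$ is invertible at some point of $\{\re\omega>0\}$. Lemma \ref{lemF} and the analytic Fredholm theorem then show that
\begin{equation}\label{discrete}
\CL_0(\omega,jk)\ \text{ is invertible outside a discrete subset of }\{\re\omega>0\}.
\end{equation}
This allows us to follow the eigenvalue $\omega_{11}=-ikc$ for $\beta>0$.

\begin{lemma}\label{lem41}
For small $\beta$ there are $\omega_\beta$ and $\Xi_\beta$ such that $\CL_\beta(\omega_\beta,k)\Xi_\beta=0$ and $\Xi_\beta$ has norm one in the space of \eqref{op}. Moreover, $\omega_\beta\to\omega_{11}$ as $\beta\to0$, and $\|w_\beta\|\ge C^{-1}$.
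\end{lemma}
\begin{proof}
On a small circle around $\omega_{11}$, the inverse of $\CL_\beta(\omega,k)$ exists and is bounded uniformly for small $\beta$. Suppose that it existed in the whole disk along a sequence $\beta\to0$. By the maximum principle it would be uniformly bounded at $\omega_{11}$, and $\CL_0(\omega_{11},k)$ would be injective. This is false, so $\omega_\beta$ and $\Xi_\beta$ exist.

Since $\CL_0(\omega_{11},k)\Xi_\beta\to0$ and this operator is Fredholm, the distance from $\Xi_\beta$ to its kernel tends to zero. By Proposition \ref{prop3}, $\|w\|$ is a norm on this finite-dimensional kernel. The lower bound follows.
\end{proof}

\section{Nonlinear instability}

\subsection{Semi-Lagrangian coordinates}
The term $v\pa_y\varpi$ in the continuity equation cannot be estimated in $H^1$ by the norm of $\CX$. To remove it, we put $y=\eta+\zeta(\tau,\xi,\eta)$, where
\begin{equation}\label{zeta}
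\pa_\tau\zeta+\big(U_s(\eta+\zeta)+u\big)\pa_\xi\zeta=v,\qquad \zeta|_{\eta=\pm1}=0 .
\end{equation}
We regard $\Xi$ as a function of $(\tau,\xi,\eta)$, while the background flow and $F$ are still evaluated at $y=\eta+\zeta$. This is a nonlinear version of Alinhac's good unknown \cite{Al}. With $J=1+\pa_\eta\zeta$, the operators in \eqref{red} become
\begin{equation}\label{subst}
\nabla\mapsto\big(\pa_\xi-J^{-1}\pa_\xi\zeta\,\pa_\eta,\ J^{-1}\pa_\eta\big),\qquad D\mapsto\pa_\tau+\big(U_s(\eta+\zeta)+u\big)\pa_\xi .
\end{equation}
From here on $\nabla$, $\dv$ and $\langle p\rangle$ refer to $(\xi,\eta)$. The change in $\langle p\rangle$ is harmless, since the derivation of \eqref{red} used only that it is a function of time. We multiply the continuity equation by $J$. It becomes
\begin{equation}\label{cont}
\begin{gathered}
J\big(D(\varpi-\theta)-\chi(\eta+\zeta)v\big)+\dv\bv+\dv R_\zeta=0,\\
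R_\zeta=(u\pa_\eta\zeta,-u\pa_\xi\zeta),\qquad \dv R_\zeta=\pa_\xi u\,\pa_\eta\zeta-\pa_\eta u\,\pa_\xi\zeta .
\end{gathered}
\end{equation}
After the substitution \eqref{subst}, $\Xi=0$ solves \eqref{red} whatever $\zeta$ is. Hence the linear part of these equations does not contain $\zeta$, and it equals $\CL_\beta\Xi$. We write them together with \eqref{zeta} as
\begin{equation}\label{abs}
\mathbb{L}(\Xi,\zeta)=\CN(\Xi,\zeta),\qquad \mathbb{L}(\Xi,\zeta)=\big(\CL_\beta\Xi,\ (\pa_\tau+U_s\pa_\xi)\zeta-v\big),
\end{equation}
where $\CN$ collects the terms of order at least two.

\subsection{Spaces of series}
Let $0<\delta\le\sigma/2$, to be fixed below. We consider formal series
\begin{equation}\label{series}
f=\sum_{n\ge1}\sum_{|j|\le n}\sum_{l\ge0}f_{njl}(\eta)\,\frac{\tau^l}{l!}\,e^{\omega_{nj}\tau+ijk\xi}.
\end{equation}
The powers of $\tau$ allow for resonances. A norm $\|\cdot\|_{\mathsf B}$ on functions of $\eta$, which may depend on $(n,j)$, defines a Banach space of series, denoted by the same letter, with
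\begin{equation}\label{norm}
\|f\|_{\mathsf B}=\sum_{n,j}\ \sup_{l\ge0}\ (n\delta)^{-l}\|f_{njl}\|_{\mathsf B}.
\end{equation}
In this way we obtain the spaces $\CX$ and $\CY$. We use three properties of \eqref{norm}.

First, $\pa_\tau$ acts on $(f_{njl})_{l\ge0}$ as $\omega_{nj}+\mathsf{S}$, where the shift $(\mathsf{S}f)_l=f_{l+1}$ has norm at most $n\delta$. So $\pa_\tau$ and $\pa_\xi$ both cost at most a factor $Cn$.

Second, $\omega_{nj}$ is additive in $(n,j)$, and $\sum_{l_1+l_2=l}\binom{l}{l_1}(n_1\delta)^{l_1}(n_2\delta)^{l_2}=((n_1+n_2)\delta)^l$. So a bilinear estimate for the product of two coefficients, with indices $(n_1,j_1)$ and $(n_2,j_2)$, implies the same estimate for the product of two series.

Third, for $\tau\le0$ the sum over $l$ in \eqref{series} is bounded by $e^{n\sigma\tau/2}$ times the supremum in \eqref{norm}. So the series converge for $\tau\le0$, and formal identities between them are identities between functions.

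We need the following norms on coefficients:
\begin{gather*}
\|f\|_{\mathsf L}=\|f\|,\qquad \|f\|_{\mathsf W}=W\|f\|,\qquad \|f\|_{\mathsf H}=N\|f\|+\|\nabla f\|,\\
\|f\|_{\mathsf G}=W\|f\|+\|\nabla f\|,\qquad \|f\|_{\mathsf K}=W\big(\|f\|+\|\nabla f\|\big),\\
\|f\|_{\mathsf E}=\|f\|+\|\nabla f\|+\|\nabla^2f\|,\qquad \|f\|_{\mathsf Z}=N^2\|f\|_{\mathsf E}.
\end{gather*}
In $\mathsf E$ and $\mathsf Z$ the coefficients vanish at $\eta=\pm1$.

\begin{lemma}\label{lem51}
On a ball around $0$ whose radius does not depend on $\beta$, $\CN$ maps $\CX\times\mathsf Z$ into $\CY\times\mathsf E$, $\CN(0)=0$, and
\[
\|\CN(\Upsilon)-\CN(\tilde\Upsilon)\|_{\CY\times\mathsf E}\le C\big(\|\Upsilon\|_{\CX\times\mathsf Z}+\|\tilde\Upsilon\|_{\CX\times\mathsf Z}\big)\|\Upsilon-\tilde\Upsilon\|_{\CX\times\mathsf Z}.
\]
\end{lemma}
\begin{proof}
The weights $N$, $W$ and $N^2$ are subadditive in $n$ and at least $1$. Also $\|f\|_\infty\lesssim\|f\|+\|\nabla f\|$. It follows that $\mathsf K\subset\mathsf G\subset\mathsf H$ and $\mathsf E$ are Banach algebras, and that
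\[
\|fg\|_{\mathsf L}\lesssim\|f\|_{\mathsf H}\|g\|_{\mathsf L},\qquad \|fg\|_{\mathsf W}\lesssim\|f\|_{\mathsf K}\|g\|_{\mathsf W},\qquad M^2\|f\|_{\mathsf W}\le2\|f\|_{\mathsf H}.
\]
By \eqref{sector}, the norm of $\Upsilon=(\Xi,\zeta)$ in $\CX\times\mathsf Z$ controls
\[
\begin{array}{llll}
\varpi,\ \theta,\ w,\ \zeta,\ \nabla(\theta,w,\zeta)&\text{in }\mathsf K,\qquad&\nabla^2(\theta,w,\zeta)&\text{in }\mathsf W,\\
\bv,\ \pa_\tau(\varpi,\theta,w),\ \pa_\xi\varpi&\text{in }\mathsf G,&\pa_\tau\bv,\ \nabla^2\bv,\ \nabla p&\text{in }\mathsf L,\\
\nabla\bv&\text{in }\mathsf H,&\bv,\ \zeta,\ \pa_\xi\zeta&\text{in }\mathsf E.
\end{array}
\]
Call an expression {\it of type $\mathsf B$} if it is an analytic function of $\eta$ and of quantities which this list controls in the algebra $\mathsf B$. Its Taylor coefficients of order $i$ in these quantities are bounded in $C^2[-1,1]$ by $C^{i+1}$. So its Taylor series converges in $\mathsf B$ on a fixed ball, and the part of order at least two obeys the estimate in the lemma. It remains to inspect the equations.

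In the momentum equation, each term is of type $\mathsf H$, possibly multiplied by one of $\pa_\tau\bv,\nabla^2\bv,\nabla p,\nabla^2\zeta$. So the nonlinear part is controlled in $\mathsf L$.

In the equations for $w$ and $\theta$, the term $M^2S:\nabla\bV$ is $M^2$ times an expression of type $\mathsf H$. Every other term is of type $\mathsf G$, or is of type $\mathsf K$ multiplied by one of $\nabla^2(\theta,w,\zeta)$. So the nonlinear part is controlled in $\mathsf W$.

In \eqref{cont}, the first term is of type $\mathsf G$. We take its nonlinear part as $g_0$, and $R_\zeta$ as $R$, up to sign. The field $R_\zeta$ vanishes on the walls, and on coefficients
\[
(n_1+n_2)\|u\nabla\zeta\|\le2\,n_1\|u\|\;n_2\|\nabla\zeta\|_\infty\lesssim[u]\,\|\zeta\|_{\mathsf Z}.
\]
Moreover, $\dv R_\zeta$ is of type $\mathsf H$. Together these bounds control all the terms of $\|\cdot\|_{\CY}$ which involve $f_0$.

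Finally, the nonlinear part of \eqref{zeta} is of type $\mathsf E$.
\end{proof}

\subsection{Solvability of the linear problem}

\begin{lemma}\label{lem52}
One can choose $\delta$ so that, for all small $\beta$, the operator $\mathbb{L}$ has a right inverse $\CR:\CY\times\mathsf E\to\CX\times\mathsf Z$ which is bounded uniformly in $\beta$ and maps real series to real series.
\end{lemma}
\begin{proof}
Let $\CM\Xi=(\varpi-\theta,\rho_s\bv,\rho_sw,\theta-b\varpi)$ be the coefficient of $\omega$ in $\CL_\beta$. For each $(n,j)$ we have to solve
\begin{equation}\label{rec}
\CL_\beta(\omega_{nj},jk)\Xi_l+\CM\Xi_{l+1}=f_l,\qquad l\ge0 .
\end{equation}
The definitions of the norms give $n\|\CM\Xi\|_{\CY}\lesssim\|\Xi\|_{\CX}$. So $\CM\mathsf{S}$ has norm $O(\delta)$. For $n\ge n_0$ and small $\delta$, \eqref{rec} is solved by Proposition \ref{prop4} and a Neumann series. In the same way, since $\|\Lambda^{-1}\|_{C^2}\lesssim n^{-1}$, the operator $\Lambda+\mathsf{S}:\mathsf Z\to\mathsf E$ has a uniformly bounded inverse for all $n\geq1$. This determines $\zeta$ once $\Xi$ is known.

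Finitely many pairs $(n,j)$ with $n<n_0$ remain. By \eqref{discrete}, we can choose the small number $\delta$ so that $\CL_0(\omega,jk)$ is invertible on each of the circles $|\omega-\omega_{nj}|=n\delta$. For small $\beta$, the inverse of $\CL_\beta$ is then holomorphic and uniformly bounded on a fixed annulus around each circle. Its Laurent series satisfies
\[
\CL_\beta(\omega_{nj}+\omega,jk)^{-1}=\sum_{i\in\mathbb{Z}}\omega^i\CR_i,\qquad \sum_{i\in\mathbb{Z}}(n\delta)^i\|\CR_i\|_{\CY\to\CX}\le C .
\]
Comparing powers of $\omega$, we see that $\CL_\beta(\omega_{nj},jk)\CR_i+\CM\CR_{i-1}$ is the identity for $i=0$ and vanishes otherwise. Hence
\[
\Xi_l=\sum_{l'\ge0}\CR_{l'-l}f_{l'}
\]
solves \eqref{rec}, and $(n\delta)^{-l}\|\Xi_l\|_{\CX}\le C\sup_{l'}(n\delta)^{-l'}\|f_{l'}\|_{\CY}$. Since $\mathbb{L}$ has real coefficients, we may take the real part of the solution when the source is real.
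\end{proof}

We can now sum the series.

\medskip
{\bf Proof of Theorem \ref{thm1}:} Let $\beta=\eps/\nu$ be so small that Lemmas \ref{lem41}, \ref{lem51} and \ref{lem52} apply, $\beta_\perp\ge\frac12$, and $|\omega_\beta-\omega_{11}|\le\delta$. The real growing mode
\[
\Xi^{(1)}=\re\big(e^{\omega_\beta\tau+ik\xi}\,\Xi_\beta(\eta)\big)
\]
is a series \eqref{series} with $n=1$ and $j=\pm1$. Its coefficients are $\frac12(\omega_\beta-\omega_{11})^l\Xi_\beta$ and their conjugates. So it is bounded in $\CX$. Let $\zeta^{(1)}\in\mathsf Z$ solve $(\pa_\tau+U_s\pa_\xi)\zeta^{(1)}=v^{(1)}$, and put $\Upsilon^{(1)}=(\Xi^{(1)},\zeta^{(1)})$. Then $\mathbb{L}\Upsilon^{(1)}=0$.

Let $r>0$ be small, independently of $\beta$. By Lemmas \ref{lem51} and \ref{lem52}, the map
\[
\Upsilon\mapsto r\Upsilon^{(1)}+\CR\CN(\Upsilon)
\]
is a contraction on a ball of radius $Cr$ in the real series of $\CX\times\mathsf Z$. Its fixed point solves \eqref{abs} and satisfies
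\begin{equation}\label{fp}
\|\Upsilon-r\Upsilon^{(1)}\|_{\CX\times\mathsf Z}\le Cr^2 .
\end{equation}
For $\tau\le0$ we have $|\zeta|+|\nabla\zeta|\le Cr$. So $\eta\mapsto\eta+\zeta$ is a diffeomorphism of $[-1,1]$, and we obtain a solution of \eqref{red}. By Lemma \ref{lemA3}, all derivatives of $\Xi$ and $\zeta$ are $O(e^{\sigma\tau/2})$ for $\tau\le-1$, uniformly in $\beta$. The same then holds for $\Xi$ in the variables $(\tau,\xi,y)$. We shift time by setting $\tau=\beta t-1$. Then \eqref{ansatz} is a smooth solution of \eqref{NS} for $t\le0$, and \eqref{main1} holds with $\sigma_0=\sigma/(2\nu)$.

It remains to prove \eqref{main2}. We have $|y-\eta|\le Cr$, and $w_\beta$ is uniformly Lipschitz. So at $t=0$, \eqref{fp} gives
\[
\vec U\cdot\vec e_\perp=\beta_\perp\Big(U_s(y)+r\re\big(e^{-\omega_\beta+ik\xi}w_\beta(y)\big)+O(r^2)\Big).
\]
The second term is orthogonal to all functions of $y$ alone. By Lemma \ref{lem41}, its $L^2$ norm is at least $C^{-1}r$. Hence the left hand side of \eqref{main2} is at least $C^{-1}r-Cr^2$. We fix $r$ so small that this is a positive number $\delta_0$. \qed

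\medskip
{\bf Proof of Corollary \ref{cor}:} In the isentropic case put $\rho=e^\varpi$ and $M^2=\beta^2/P'(1)$. The reduced system consists of the first three equations of \eqref{red}, with $T_s=1$ and $\theta=\chi=0$. The only other change is that the factor $e^\varpi$ in front of $\nabla p$ becomes $e^\varpi P'(e^\varpi)/P'(1)$. This factor is analytic and equals $1$ at $\varpi=0$. All the proofs apply after $\theta$ and its equation are deleted. In particular, \eqref{en2} follows from \eqref{C} alone, and \eqref{tot} is \eqref{C} with $b=0$.

In the incompressible case use the same system with $M=0$ and the factor $1$. Then $\varpi$ depends only on time. Integrating the continuity equation over a period cell in $(\xi,y)$ shows that $\varpi$ is constant, and hence zero. So $\rho=1$ and $\dv\bv=0$, and the velocity in \eqref{ansatz} solves the incompressible equations with pressure $\beta^2p$. \qed

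\section{Appendices}

We begin with the existence of the background flow.

\begin{lemma}\label{lemA1}
Let $F>0$, and let $\mu$ and $\kappa$ have positive lower bounds on $[T_0,\infty)$, where $T_0=\min T_\pm$. Then \eqref{steady} has a solution which satisfies the boundary conditions and \eqref{as}.
\end{lemma}
\begin{proof}
Given a continuous function $T\ge T_0$, solve $(\mu(T)U')'=-F/T$ with $U(\pm1)=0$. The stress $\Sigma=\mu(T)U'$ is strictly decreasing and changes sign. So $U$ satisfies \eqref{as}, and $|\Sigma|\le2\|F\|_\infty/T_0$. The function $\mathcal{K}(T)=\int_{T_0}^T\kappa$ maps $[T_0,\infty)$ onto $[0,\infty)$. Define $\tilde T$ by
\[
\mathcal{K}(\tilde T)''=-(\gamma-1)m^2\Sigma^2/\mu(T),\qquad \tilde T(\pm1)=T_\pm .
\]
Then $\mathcal{K}(\tilde T)$ is concave, non-negative, and bounded in $C^2$ independently of $T$. So the continuous map $T\mapsto\tilde T$ has a fixed point by Schauder's theorem.
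\end{proof}

The next estimate for the Airy operator was used in Lemma \ref{lem31}. We keep the notation \eqref{scal} and \eqref{wt}.

\begin{lemma}\label{lemA2}
Let $a$ be positive and continuous on $[-1,1]$. For small $h$ and $\hat c\in\CB$, every $f\in C^2[-1,1]$ with $f(\pm1)=0$ satisfies
\[
\|f\|_*\lesssim\|g\|_\infty,\qquad\text{where } g=d^{-1}\big(i(U_s-c)f-h^3af''\big).
\]
\end{lemma}
\begin{proof}
The equation gives $L^2|f''|\lesssim\|f\|_\infty+\|g\|_\infty$. On an interval of length $L(y)\le h$ containing $y$, the function $d$ varies at most by a factor $2$. Interpolation on such an interval gives the same bound for $L|f'|$. So it suffices to bound $\|f\|_\infty$.

Otherwise there is a sequence with $h\to0$, $\|f\|_\infty=|f(y_h)|=1$ and $\|g\|_\infty\to0$. We pass to subsequences. If $d(y_h)/h\to\infty$, then $f(y_h+L(y_h)Y)$ converges locally to a bounded non-zero solution on $\mathbb{R}$ of $f''=ia_*f$, with a constant $a_*>0$. No such solution exists.

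If $d(y_h)/h$ is bounded, then at one of the walls $f(\pm(1-hY))$ converges locally to a bounded non-zero solution on $Y\geq0$ of
\[
a(\pm1)f''=i(a_\pm Y-\hat c)f,\qquad f(0)=0 .
\]
A bounded solution of this Airy equation decays exponentially. Testing with $f$ gives $a(\pm1)\int|f'|^2+\im\hat c\int|f|^2=0$, a contradiction.
\end{proof}

We turn to the smoothness of the solution constructed in Section 5.

\begin{lemma}\label{lemA3}
For small $r$, the solution \eqref{fp} is smooth for $\tau\le-1$. Each derivative of $(\Xi,\zeta)$ is $O(e^{\sigma\tau/2})$, uniformly in $\beta$.
\end{lemma}
\begin{proof}
Say that $f\in\mathcal{C}^q$ if $|\pa_\eta^l\pa_\tau^i\pa_\xi^jf|\le C_{lij}e^{\sigma\tau/2}$ for $\tau\le-1$, $l\le q$ and all $i,j$, uniformly in $\beta$. For $\tau\le-1$ we have $n^ie^{n\sigma\tau/2}\le C_ie^{\sigma\tau/2}$. Hence \eqref{fp} gives
\begin{equation}\label{ind}
\bv,\ w,\ \theta,\ \zeta\in\mathcal{C}^q,\qquad p\in\mathcal{C}^{q-1}
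\end{equation}
for $q=1$. It also shows that all $(\tau,\xi)$-derivatives of $\psi_1=\pa_\eta p$ and $\psi_2=\pa_\eta^2\zeta$ decay exponentially in $L^2_\eta$. So for almost every $\eta$, these two functions are smooth in $(\tau,\xi)$ and tend to zero with their derivatives as $\tau\to-\infty$.

Assume \eqref{ind} for some $q\ge1$. The equations are affine in $\pa_\eta^2(\bv,w,\theta)$, $\psi_1$ and $\psi_2$, and all other unknown quantities in them belong to $\mathcal{C}^{q-1}$. For small $r$, the equations for $\bv,w,\theta$ express $\pa_\eta^2(\bv,w,\theta)$ in terms of $\psi_1$ and $\psi_2$. So it is enough to show that $\psi_1,\psi_2\in\mathcal{C}^{q-1}$.

Differentiate \eqref{cont} once and \eqref{zeta} twice in $\eta$, and substitute for $\pa_\eta^2\bv$. With $\Gamma=(\nu(2\mu_s+\lambda_s))^{-1}>0$, we obtain
\begin{equation}\label{psi}
\begin{aligned}
M^2D\psi_1+\Gamma\psi_1&=\Gamma_{11}\psi_1+\Gamma_{12}\psi_2+g_1,\\
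D\psi_2-\Gamma\psi_1&=\Gamma_{21}\psi_1+\Gamma_{22}\psi_2+g_2 .
\end{aligned}
\end{equation}
Here $\Gamma_{ij},g_i\in\mathcal{C}^{q-1}$ and $|\Gamma_{ij}|\le Cre^{\sigma\tau/2}\le\Gamma/2$. Along the characteristics of $D$, on which $\eta$ is constant, $\Psi=M^2|\psi_1|+\frac13|\psi_2|$ satisfies $D\Psi\le Ce^{\sigma\tau/2}(\Psi+1)$. By Gronwall's inequality, $|\psi_2|\lesssim e^{\sigma\tau/2}$. The first equation then gives $M^2D|\psi_1|+\frac12\Gamma|\psi_1|\le Ce^{\sigma\tau/2}$. So $|\psi_1|\lesssim e^{\sigma\tau/2}$, uniformly in $M$.

Now apply $\pa_\eta^l\pa_\tau^i\pa_\xi^j$ to \eqref{psi}, with $l\le q-1$, using difference quotients in $\eta$. We argue by induction on $(l,i,j)$ in the lexicographic order. Write $D=\pa_\tau+V_1\pa_\xi$. The derivatives solve a system of the form \eqref{psi}, in which $D$ is replaced by $D+j\pa_\xi V_1$ and the new sources contain only earlier derivatives. Since $\pa_\xi V_1=O(e^{\sigma\tau/2})$, the extra term is removed by a bounded integrating factor. The same estimate therefore applies, and \eqref{ind} holds for $q+1$.
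\end{proof}

Finally, we treat incompressible shear layers above a single wall, kept steady by a force as in \cite{BG1}.

\begin{proposition}\label{propA}
Let $U_s$ be smooth on $[0,\infty)$ with $U_s(0)=0$, and let $U_s'$ and its derivatives decay exponentially. Suppose that, for one viscosity $\nu>0$ and one $k>0$, the linearized two-dimensional Navier-Stokes operator around $U_s$ on $(\mathbb{R}/\frac{2\pi}{k}\mathbb{Z})\times\mathbb{R}_+$, with the no-slip condition, has an $L^2$ eigenvalue with positive real part. Then the conclusions of Theorem \ref{thm1} on the velocity hold for the three-dimensional incompressible equations in $\{y>0\}$, with viscosity $\eps\le\nu/2$ and force $-\eps U_s''\vec e_1$.
\end{proposition}

By \cite{GGN1}, the profile $U_s=1-e^{-y}$, for example, has such an eigenvalue for small $\nu$ and suitable $k$.

\begin{proof}
The reduced system is
\[
D\bv+U_s'v\,\mathbf{e}+\nabla p=\nu\Delta\bv,\qquad \dv\bv=0,\qquad Dw+U_s'v=\nu\Delta w .
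\]
It does not contain $\beta$. After the Leray projection, it has the form $\pa_\tau\Upsilon=\mathcal{A}\Upsilon+\mathcal{Q}(\Upsilon,\Upsilon)$ for $\Upsilon=(\bv,w)\in L^2$. The operator $\mathcal{A}$ generates an analytic semigroup, and $\mathcal{Q}$ is bounded from $H^{3/2}\times H^{3/2}$ to $L^2$.

Without the relatively compact terms $U_s'v$, the operator $\mathcal{A}$ is dissipative. So its spectrum in the right half plane consists of isolated eigenvalues. By assumption there is at least one. Choose one with the largest real part $\sigma$, and an eigenfunction with a single Fourier mode in $\xi$. By dissipativity, $U_s'v\not\equiv0$. Hence this Fourier mode is not zero, and $w\not\equiv0$. Let $\Upsilon^{(1)}(\tau)$ be the corresponding real growing solution.

We have $\|e^{\tau\mathcal{A}}\|_{L^2\to H^{3/2}}\le C\tau^{-3/4}e^{3\sigma\tau/2}$ for $\tau>0$. So for small $r$, the equation
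\[
\Upsilon(\tau)=r\Upsilon^{(1)}(\tau)+\int_{-\infty}^\tau e^{(\tau-\tau')\mathcal{A}}\mathcal{Q}(\Upsilon,\Upsilon)(\tau')\,\dd\tau'
\]
is solved by contraction in the norm $\sup_{\tau\le0}e^{-\sigma\tau}\|\Upsilon\|_{H^{3/2}}$, and $\Upsilon=r\Upsilon^{(1)}+O(r^2e^{2\sigma\tau})$. Parabolic regularity gives the decay in every $C^q$. For a small fixed $r$, $w(0)$ has a positive distance from the functions of $y$ alone. We insert this one solution in \eqref{ansatz} with $\beta=\eps/\nu$, and obtain \eqref{main1} and \eqref{main2}.
\end{proof}

\end{document}
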